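\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Hq}{\mathbb H}
\newcommand{\Sch}{\mathscr S}
\newcommand{\Ca}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\db}{\bar\partial}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Multi-scale Blowups of the Davey--Stewartson II Equation]{Multi-scale Finite-time Blowups of the Focusing Davey--Stewartson II Equation from Schwartz Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finite-time blowups of the focusing Davey--Stewartson II equation from Schwartz data, and we determine all their rates below twice the mass of the lump soliton. In this range every blowup concentrates one lump, whose scale is smooth up to the blowup time $T$. Conversely, every smooth function that first vanishes at $T$ is the scale of such a blowup. Blowup can therefore be arbitrarily fast, and the conjectured universal scale $T-t$ gives only the slowest rate. We also construct two-scale blowups, in which lumps at distance $(T-t)^{1/2}$ from each other collide while their widths shrink faster. The proofs analyze the degenerate zeros of the denominator in an explicit solution formula.
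\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the singularities of the focusing Davey--Stewartson II (DS II) equation
\begin{equation}\label{DS}
iq_t+(\partial^2+\db^2)q+4q\operatorname{Re}\big(\partial\db^{-1}|q|^2\big)=0,\qquad z=x+iy\in\C,
\end{equation}
where $\partial=\frac12(\partial_x-i\partial_y)$ and $\db=\frac12(\partial_x+i\partial_y)$. It is an integrable model for packets of shallow water waves \cite{DS}. It is critical for the conserved mass $\|q\|_{L^2}^2$ and locally well posed in $L^2$ \cite{GS}. The defocusing equation is globally well posed, as shown by Sung \cite{Sung}, Perry \cite{P1} and Nachman--Regev--Tataru \cite{NRT} in increasing generality. The focusing equation has the stationary lumps \cite{APP}
\[
Q_\lambda(z)=\frac{\lambda}{|z|^2+|\lambda|^2},\qquad \lambda\in\C\setminus\{0\},
\]
of mass $\pi$, width $|\lambda|$ and height $1/|\lambda|$.

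Ozawa \cite{Oz} obtained a finite-time blowup by applying the pseudo-conformal symmetry to the lump. His solution has width proportional to $T-t$ and is not in $H^1$. Taimanov \cite{Ta} and Y.~C.~Huang \cite{Hu} found singular rational solutions by applying the Moutard transformation to polynomials. All these solutions have algebraic tails. Klein--Saut \cite{KS} pointed out that no proof of blowup was known for localized data such as large Gaussians, and to our knowledge none has since been given for any Schwartz datum. On the basis of simulations, Klein--Stoilov \cite{KSt} conjectured that blowup always has the lump as its profile and Ozawa's $T-t$ as its scale.

We first study one-scale blowups,
\begin{equation}\label{one}
q(z,t)=Q_{\lambda(t)}\big(z-X(t)\big)+o\big(|\lambda(t)|^{-1}\big)\quad\text{uniformly in $z$ as }t\to T-0 .
\end{equation}
Every finite-time blowup from Schwartz data of mass less than $2\pi$ has this form, with $\lambda$ and $X$ smooth up to $t=T$ (Theorem \ref{thm:class}). Conversely, every smooth $\lambda$ that first vanishes at $T$ occurs, for Schwartz solutions of mass arbitrarily close to $\pi$ (Theorem \ref{thm:law}). So the conjectured profile is correct in this range of masses, and the conjectured scale is false. In fact there is no upper bound on the blowup rate.

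We then construct two-scale blowups,
\begin{equation}\label{two}
q(z,t)=\sum_{\nu=1}^N Q_{c_\nu(T-t)^{p/2}}\big(z-r_\nu(t)(T-t)^{1/2}\big)+o\big((T-t)^{-p/2}\big),
\end{equation}
where the $r_\nu(T)$ are proportional to the zeros of the $N$-th Hermite polynomial (Theorem \ref{thm:two}). We obtain every $N\ge2$ with $p=2$, and every integer $p\geq2$ with $N=2$. The mass can be arbitrarily close to $N\pi$, so the bound $2\pi$ in the classification is sharp.

The guiding idea comes from the work of Huang--Qin--Wang \cite{HQW} on the Constantin--Lax--Majda model. There the solution is an explicit quotient with a complex denominator. When the zero of the denominator is degenerate, one real component vanishes along curves $x\approx\pm r(T-t)^{1/2}$, which are tracked by the implicit function theorem. The other component, evaluated on these curves, sets the width of the peak, and more degenerate data give narrower peaks. We find the same structure for \eqref{DS}, with a quaternionic denominator. Its first complex component locates the lumps and its second gives their widths. Here the denominator depends nonlocally on the data, so the main task is to produce the required degeneracy. We do this with small high-frequency perturbations of the scattering data.

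The solution formula is the inverse scattering transform \cite{FA,Sung}. For large focusing data it meets exceptional points, which were studied by Lakshtanov--Vainberg \cite{LV} and, near the lump, by Perry \cite{P2}. We prove the version that we need. Our mass inequality for zero modes is a planar form of the inequalities of B\"ar \cite{Bar} and Ferus--Leschke--Pedit--Pinkall \cite{FLPP}. Polynomial solutions of the free equation, which give the leading term of our denominator, also underlie \cite{Ta,Hu}. Power-law scales and collisions can be anticipated from those rational formulas.

Related phenomena are known for other critical equations. That radiation can select a blowup rate was shown for wave maps by Jendrej--Lawrie--Rodriguez \cite{JLR}. Martel--Rapha\"el \cite{MR} constructed colliding bubbles for the mass-critical Schr\"odinger equation. Quantized rates were constructed and classified for the Calogero--Moser derivative NLS in \cite{JK,JKKK}, and Chen--Lenzmann \cite{CL} derived blowup for its periodic version from an explicit formula.

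\section{Multi-scale blowups of the DS II equation}\label{sec:main}

A \emph{Schwartz solution} is a solution in $C^\infty(I;\Sch)$, where $I$ is an interval and $\Sch$ is the Schwartz class on $\C$. Such solutions are unique, by the $L^2$ energy estimate for a difference. We begin with the solution formula, whose proof is given in Section \ref{sec:quat}.

Write quaternions as $w=w_1+w_2j$ with $w_1,w_2\in\C$, so that $jc=\bar cj$ for $c\in\C$. The operators $\partial,\db$ act on each component. Let $\Ca=\db^{-1}$ be convolution with $1/(\pi k)$, and let $E_0$ be the space of bounded continuous functions $\C\to\Hq$. For $u\in\Sch$ consider
\begin{equation}\label{dirac}
\db w=ujw,\qquad w=w(k),
\end{equation}
and the compact, right $\Hq$-linear operator $K_uw=\Ca(ujw)$ on $E_0$. If $w$ is bounded and $\db w$ is Schwartz, then $w$ has the differentiable expansion
\[
w\sim w(\infty)+\sum_{r\ge1}k^{-r}\mu_r(w),\qquad \mu_r(w)=\frac1\pi\int k^{r-1}\db w\,dk,
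\]
where $dk$ is area measure. This applies to all bounded solutions of \eqref{dirac}.

A \emph{mode} of $u$ is a nonzero solution of \eqref{dirac} that tends to $0$ at infinity, that is, a nonzero element of $\ker(I-K_u)$. Its \emph{order} is the least $N$ with $\mu_N\ne0$. The map $w^\dagger=w_1-\bar w_2j$ reverses products. A \emph{co-mode} of $u$ is a function $n$ such that $n^\dagger$ is a mode of $\bar u$. It satisfies $\frac12(\partial_{k_1}n+\partial_{k_2}n\,i)=-nuj$, where $k=k_1+ik_2$. Hence, for all smooth $w$,
\begin{equation}\label{green}
\int_{|k|<r}n\,(\db w-ujw)\,dk=\frac12\int_0^{2\pi}(n\,k\,w)\big|_{k=re^{i\vartheta}}\,d\vartheta .
\end{equation}
Put
\[
\theta=kz+ik^2t,\qquad u_{z,t}=e^{\bar\theta-\theta}u,\qquad \Sigma(u)=\{(z,t):u_{z,t}\text{ has a mode}\}.
\]

\begin{lemma}[Modes]\label{lem:modes}
Let $u\in\Sch$.
\begin{enumerate}
\item $u$ has a mode if and only if it has a co-mode.
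\item Every mode has a finite order $N$, and $\pi N\le\|u\|_{L^2}^2$.
\item If $m$ is a mode of order $N$ and $\|u\|_{L^2}^2<\pi(N+1)$, then every mode of $u$ lies in $m\Hq$, and $(z,0)\notin\Sigma(u)$ for $z\neq0$.
\end{enumerate}
\end{lemma}

\begin{proposition}[Solution Formula]\label{prop:formula}
For $u\in\Sch$ and $(z,t)\notin\Sigma(u)$, define
\begin{equation}\label{formula}
m=(I-K_{u_{z,t}})^{-1}1,\qquad q(z,t)=-\overline{\mu_1(m)_2}.
\end{equation}
\begin{enumerate}
\item $\Sigma(u)$ is compact, and $q$ is bounded on every closed set disjoint from it.
\item If $\Sigma(u)$ does not meet $\C\times I$, then $q$ is a Schwartz solution of \eqref{DS} on $I$, of mass $\|u\|_{L^2}^2$.
\item If $q_0\in\Sch$ and $\Sigma(q_0)$ does not meet $\C\times\{0\}$, then there is $u\in\Sch$ such that $\Sigma(u)$ does not meet $\C\times\{0\}$ and $q(\cdot,0)=q_0$.
\end{enumerate}
\end{proposition}

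\subsection{The denominator}
Near a point of $\Sigma(u)$ we rewrite \eqref{formula} as a quotient. Fix $\rho,\rho'\in C_c^\infty(\C;\Hq)$, let $\ell(w)=\int\rho'w\,dk$, and define
\[
\cP_u(w,\kappa)=\big(w-K_uw-(\Ca\rho)\kappa,\ \ell(w)\big)\quad\text{on }E_0\times\Hq .
\]
This operator has index zero. Suppose that the modes of $u$ lie in $m\Hq$ for a mode $m$, that $n$ is a co-mode, and that $\ell(m)=1$ and $\int n\rho=\pi$. Then \eqref{green} gives
\begin{equation}\label{kappa}
\cP_u(w,\kappa)=(c+\Ca h,c')\quad\Longrightarrow\quad \kappa=\Big(\lim_{k\to\infty}nk\Big)c-\frac1\pi\int nh\,dk
\end{equation}
for constants $c,c'$ and Schwartz $h$. In particular $\cP_u$ is injective, hence invertible.

Whenever $\cP_{u_{z,t}}$ is invertible, set
\[
(m^\sharp,M)=\cP_{u_{z,t}}^{-1}(0,1),\qquad (m^\flat,B)=\cP_{u_{z,t}}^{-1}(1,0),\qquad A=\mu_1(m^\sharp).
\]
These are smooth in $(z,t)$. The potential $u_{z,t}$ has a mode exactly when $M=0$. Otherwise the function $m$ in \eqref{formula} equals $m^\flat-m^\sharp M^{-1}B$, so
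\begin{equation}\label{quot}
q=\overline{(AM^{-1}B)_2}+\text{a smooth function}.
\end{equation}

Give $z,\bar z$ weight one and $t$ weight two. We write $\cO_r$ for a smooth function whose Taylor series at $(0,0)$ contains only terms of weight at least $r$. Define polynomials $P_r(z,t)$ of weight $r$ by $e^{-\theta}=\sum_rP_rk^r$. Then $\partial_zP_r=-P_{r-1}$. The generating function of the Hermite polynomials $H_r$ gives
\[
P_r(2e^{-i\pi/4}h\sigma,-\sigma^2)=(-e^{-i\pi/4}\sigma)^rH_r(h)/r!\,.
\]
Let $h_1<\dots<h_N$ be the zeros of $H_N$, and put $Z_\nu^0=2e^{-i\pi/4}h_\nu$. These zeros are simple, so $a_\nu=P_{N-1}(Z_\nu^0,-1)\ne0$.

\begin{proposition}[Local Structure]\label{prop:local}
Assume that $\cP_u$ is invertible, that $M(0,0)=0$, and that the mode $m^\sharp(0,0)$ has order $N$. Assume also that $\|u\|_{L^2}^2<\pi(N+1)$ and $B_*:=B(0,0)\neq0$. Let $A_*=\mu_N(m^\sharp(0,0))$ and $D=B_*^{-1}MA_*^{-1}$. Then
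\begin{equation}\label{taylor}
D=-P_N+\cO_{N+1},\qquad \mu_r(m^\sharp)=P_{N-r}A_*+\cO_{N-r+1}\quad(1\le r\le N).
\end{equation}
For small $\sigma$ there are unique smooth functions $Z_\nu(\sigma)$ with $Z_\nu(0)=Z^0_\nu$ and $D_1(\sigma Z_\nu,-\sigma^2)=0$. For $t=-\sigma^2$ with $\sigma>0$, put
\[
X_\nu=\sigma Z_\nu(\sigma),\qquad \lambda_\nu=-\overline{D_2(X_\nu,t)}\big/(a_\nu\sigma^{N-1}).
\]
For $t<0$ close to $0$, the set $\Sigma(u)$ meets $\C\times\{t\}$ if and only if some $\lambda_\nu(t)$ vanishes. If none vanishes for such $t$, then
\begin{equation}\label{lumps}
\Big\|q(t)-\sum_\nu Q_{\lambda_\nu}(\cdot-X_\nu)\Big\|_{L^\infty}=o\Big(\max_\nu|\lambda_\nu|^{-1}\Big)\quad\text{as }t\to0-.
\end{equation}
When $N=1$, the functions $X_1,\lambda_1$ are smooth in $t$ up to $t=0$, and $\lambda_1(0)=0$.
\end{proposition}

\begin{proof}
Let $m=m^\sharp(0,0)$, $P=\sum_{r\le N}P_rk^r$ and $w=Pm$. Then $w$ is bounded, $w(\infty)=P_NA_*$, and $\ell(w)=1+\cO_1$. Moreover
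\[
\db w-u_{z,t}jw=u\,(P-e^{\bar\theta-\theta}\bar P)\,jm=\cO_{N+1}
\]
as a Schwartz-valued function. Therefore
\[
(w,0)=(m^\flat,B)P_NA_*+(m^\sharp,M)\ell(w)+\cO_{N+1}.
\]
The second entry gives the first formula in \eqref{taylor}. Applying $\mu_r$ to the first entry gives the second.

By \eqref{taylor}, the function $\sigma^{-N}D_1(\sigma Z,-\sigma^2)$ is smooth in $(Z,\sigma)$ and equals $-P_N(Z,-1)$ at $\sigma=0$. The implicit function theorem yields $Z_\nu$. Since $D_2=\cO_{N+1}$, we have $\lambda_\nu=O(\sigma^2)$. When $N=1$ we have $D=z+\cO_2$, so we can solve $D_1(X,t)=0$ smoothly in $t$.

Fix a small $\varepsilon>0$, and consider first $|z-X_\nu|\le\varepsilon\sigma$. Put $a=a_\nu\sigma^{N-1}$. By \eqref{taylor}, both $d_zD-a\,dz$ and $AA_*^{-1}-a$ have size $O((\varepsilon+\sigma)|a|)$ in this disc. Since $\C$ and $\C j$ are orthogonal,
\[
D=\big(a(z-X_\nu)+D_2(X_\nu,t)j\big)\big(1+O(\varepsilon+\sigma)\big).
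\]
Thus $D$ vanishes in the disc only if $\lambda_\nu=0$, and otherwise
\[
AM^{-1}B=(z-X_\nu-\bar\lambda_\nu j)^{-1}\big(1+O(\varepsilon+\sigma)\big).
\]
By \eqref{quot}, $q=Q_{\lambda_\nu}(z-X_\nu)+O((\varepsilon+\sigma)/|\lambda_\nu|)$ there.

Outside these discs, and for $|z|+\sigma\le\delta_\varepsilon$, \eqref{taylor} gives $|D|\ge c_\varepsilon(|z|+\sigma)^N$ and $|A|\le C(|z|+\sigma)^{N-1}$. Hence $|q|\le C_\varepsilon/\sigma$. Each lump obeys the same bound outside its own disc. Finally, Lemma \ref{lem:modes}(3) and Proposition \ref{prop:formula}(1) show that for small $|t|$ the region $|z|\ge\delta_\varepsilon/2$ is free of $\Sigma(u)$, and that $q$ is bounded there. Since $\lambda_\nu=O(\sigma^2)$, letting $\sigma\to0$ and then $\varepsilon\to0$ proves \eqref{lumps}.
\end{proof}

\subsection{One-scale blowup: Classification}
The data need not satisfy any spectral assumption, because the pseudo-conformal symmetry removes their exceptional points.

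\begin{theorem}[One-scale Blowup: Classification]\label{thm:class}
Let $q_0\in\Sch$ and $\|q_0\|_{L^2}^2<2\pi$. Assume that the maximal Schwartz solution with $q(0)=q_0$ has a finite lifespan $T$. Then \eqref{one} holds for some $X,\lambda\in C^\infty([T-\delta,T];\C)$ with $\lambda(T)=0$ and $\lambda(t)\neq0$ for $t<T$.
\end{theorem}

\begin{proof}
For $\beta>0$, the function
\begin{equation}\label{pc}
q(z,t)=\frac1{1+\beta t}\exp\Big(\frac{i\beta(z^2+\bar z^2)}{4(1+\beta t)}\Big)\,\tilde q\Big(\frac z{1+\beta t},\frac t{1+\beta t}\Big)
\end{equation}
solves \eqref{DS} whenever $\tilde q$ does. The datum $q_0$ corresponds to $\tilde q(0)=(q_0)_{0,\beta/4}$. Since $\Sigma(q_0)$ is compact, Proposition \ref{prop:formula}(3) applies to $\tilde q(0)$ for large $\beta$. So $\tilde q$ is given by \eqref{formula}, with $\|u\|_{L^2}^2<2\pi$, up to the first time $\tilde T>0$ at which $\Sigma(u)$ is met. We have $\tilde T<1/\beta$, since otherwise $q$ would be global.

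Choose $(z_0,\tilde T)\in\Sigma(u)$ and replace $u$ by $u_{z_0,\tilde T}$, which translates $\tilde q$. By Lemma \ref{lem:modes}, the modes of $u$ form a quaternionic line, and its modes and co-modes have order one. Choose $\rho,\rho'$ as before \eqref{kappa}. Then $B_*=\lim nk\ne0$, and Proposition \ref{prop:local} applies with $N=1$. It gives \eqref{one} for $\tilde q$ at the time $\tilde T$.

The transformation \eqref{pc} is smooth at this time. Freezing its phase at the center of the lump changes $q$ by $o(1/|\lambda|)$. So \eqref{one} holds for $q$, with smooth $X$ and $\lambda$, at the time $\tilde T/(1-\beta\tilde T)$. This time must be $T$.
\end{proof}

\subsection{A family of degenerate potentials}\label{sec:core}
Both constructions start from the following potentials. Fix $N\ge1$. Let $\chi(r)$ be a smooth cutoff that equals $1$ near $r=0$ and vanishes for large $r$. With $r=|k|$, put
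\[
u^0=\bar k^{N-1}\,\frac{r\chi'/2-N\chi}{r^{2N}+\chi^2},\qquad m^0=\gamma\,(\bar k^N+\chi j),\qquad \frac{\gamma'}{\gamma}=-\frac{2Nr^{2N-1}+\chi\chi'}{r^{2N}+\chi^2},
\]
where $\gamma(r)=r^{-2N}$ for large $r$. In components, \eqref{dirac} reads $\db w_1=-u\bar w_2$, $\db w_2=u\bar w_1$. Substitution shows that $m^0$ is a mode of $u^0\in C_c^\infty$, and that $n^0=(k^{N-1}m^0)^\dagger$ is a co-mode. For large $k$,
\[
m^0=k^{-N},\qquad n^0=k^{-1}.
\]
If $\chi=\chi_0(r/L)$ and $L\to\infty$, then $u^0\to-N\bar k^{N-1}/(1+r^{2N})$ in $L^2$, and this limit has mass $N\pi$. Given $\varepsilon\in(0,\pi)$, we fix $L$ so that $\|u^0\|_{L^2}^2<N\pi+\varepsilon$.

Let $\rho$ and $\rho'$ be the quaternionic conjugates of $n^0$ and $m^0$, multiplied by nonnegative radial bump functions so that $\int n^0\rho=\pi$ and $\ell(m^0)=1$. Then $\cP_{u^0}$ is invertible, and $A_*=B_*=1$ for $u^0$. We keep this choice of $\rho,\rho'$ and use the potentials
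\begin{equation}\label{pert}
u=u^0+v,\qquad v(k)=R^{-2}V(k/R),
\end{equation}
where $V$ vanishes near $0$ and $R$ is large. Write $[V]=\sup_k\int|V(k')|\,|k-k'|^{-1}dk'$. Then $\|K_{v_{z,t}}\|\le R^{-1}[V]$ and $\|v\|_{L^2}=R^{-1}\|V\|_{L^2}$. So for bounded families of $V$ and large $R$, the operator $\cP_u$ is invertible, $B_*=1+O(R^{-1})$, and $\|u\|^2_{L^2}<N\pi+\varepsilon$.

\subsection{One-scale blowup: Prescribed scale}
From now on the blowup time is $T=0$.

\begin{theorem}[One-scale Blowup: Prescribed Scale]\label{thm:law}
Let $\lambda\in C^\infty([-1,0];\C)$ satisfy $\lambda(0)=0$ and $\lambda(t)\ne0$ for $t<0$. For every $\varepsilon>0$ there is a Schwartz solution on some interval $[-\delta,0)$, of mass less than $\pi+\varepsilon$, such that
\[
\|q(t)-Q_{\lambda(t)}\|_{L^\infty}=o\big(|\lambda(t)|^{-1}\big)\quad\text{as }t\to0-.
\]
\end{theorem}

\begin{proof}
Extend $\lambda$ smoothly to $\mathbb R$. Take $N=1$ and an even $V$ in \eqref{pert}. Throughout the proof $z=0$, $t=\tau/R^2$ and $\tau\in J=[-2,2]$. We define $D=B_*^{-1}MA_*^{-1}$ with $A_*=A(0,0)$, whether or not $M(0,0)$ vanishes. We will arrange that
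\begin{equation}\label{goal}
D(0,t)=-\overline{\lambda(t)}\,j\quad\text{for }|t|\le R^{-2}.
\end{equation}
Proposition \ref{prop:local} then applies with $X_1=0$ and $\lambda_1=\lambda$, and it proves the theorem.

\emph{Step 1: Symmetry.} Let $w^*(k)=iw(-k)i$. Since $u_{0,t}$ is even, the equation $\db w-u_{0,t}jw=\rho\kappa$ is preserved by $(w,\kappa)\mapsto(w^*,i\kappa i)$. Also $\ell(w^*)=-i\ell(w)i$. Hence $(m^\sharp)^*=m^\sharp$ and $(m^\flat)^*=-m^\flat$. It follows that $M\in\C j$ and $A,B\in\C$. So only the $j$-component of \eqref{goal} has to be solved.

\emph{Step 2: The linear problem.} Let $g$ be smooth and supported in $J$. Write $g(\tau)=\int e^{-i\tau\xi}\hat g(\xi)d\xi$ and $\|g\|_s=\|\jp\xi^s\hat g\|_{L^2}$. Use the coordinates $2k^2=\xi+i\eta$, so that $V_{0,\tau}=e^{-i\tau\xi}V$. Fix $\beta_0\in C_c^\infty(1,2)$ with integral one, and set
\[
V=-8\pi|k|^4\jp\xi^{-1}\beta_0(\eta/\jp\xi)\,\hat g(\xi).
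\]
This is an even Schwartz function. The map $k\mapsto(\xi,\eta)$ is two-to-one with Jacobian $16|k|^2$, so
\begin{equation}\label{rightinv}
-\frac1\pi\int|k|^{-2}e^{-i\tau\xi}V\,dk=g(\tau).
\end{equation}
On the support of $V$ we have $|k|^2\approx\jp\xi$ and $|V|\le C\jp\xi|\hat g|$. Area measure on this support projects to a bounded density in $\xi$. We also have $[V]\le C(\|V\|_{L^{3/2}}+\|V\|_{L^3})$, and $\|\jp\xi^a\hat g\|_{L^\infty}\le C_a\|g\|_a$ because $g$ is supported in $J$. H\"older's inequality now gives
\begin{equation}\label{Vbounds}
[\jp\xi^aV]\le C_a\|g\|_{a+5/4},\qquad \|\jp\xi^aV\|_{L^1}\le C_a\|g\|_{a+7/4}.
\end{equation}

\emph{Step 3: The error.} Define $\cE[g](\tau)=R^2D(0,\tau/R^2)-g(\tau)j$. Suppose that $\|g\|_5\le L_5$ and that $R$ is large in terms of $L_5$. We claim that
\begin{align}
\|\cE[g]\|_{H^5(J)}&\le C_0R^{-1},\label{E5}\\
\|\partial_\tau^s\cE[g]\|_{L^2(J)}&\le C_0R^{-1}\|g^{(s)}\|_{L^2}+C\,\Gamma\qquad(s\ge6),\label{Es}
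\end{align}
where $\Gamma=1+\|g\|_{s-1/4}$. Here $C_0$ depends on $L_5$ but \emph{not on $s$}. In this step $C$ depends only on $s$ and on a bound for $\|g\|_{s-1}$.

Let $E_1$ be the space with norm $\|\jp kw\|_{L^\infty}$. The operator $\cP_{u^0}$ is also invertible on $E_1\times\Hq$. Since $\jp k\le\jp{k'}+|k-k'|$, we have $\|K_v\|_{E_1\to E_1}\le[v]$. Also $\|K_v\|_{E_1\to E_0}\le[v/k]=R^{-2}[V/k]$. Derivatives in $\tau$ of $K_{u^0_{0,t}}$ are $O(R^{-2})$. By \eqref{Vbounds}, for $r\ge1$,
\begin{align*}
\|\partial_\tau^rK_{u_{0,t}}\|_{E_1\to E_1}&\le C_rR^{-1}(1+\|g\|_{r+5/4}),\\
\|\partial_\tau^rK_{u_{0,t}}\|_{E_1\to E_0}&\le C_rR^{-2}(1+\|g\|_{r+3/4}).
\end{align*}
Moreover $\cP_{u_{0,t}}-\cP_{u^0}=O(R^{-1})$ on both spaces. Differentiating $\cP_{u_{0,t}}(m^\sharp,M)=(0,1)$ repeatedly, we obtain for $s\ge5$
\begin{equation}\label{mbounds}
\begin{gathered}
\|\partial_\tau^r(m^\sharp-m^0)\|_{E_1}\le CR^{-1}\quad(0\le r\le s-3),\\
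\|\partial_\tau^{s-2}m^\sharp\|_{E_1}\le C\Gamma R^{-1},\qquad \|\partial_\tau^{s-1}m^\sharp\|_{E_0}\le C\Gamma R^{-2}.
\end{gathered}
\end{equation}
For $r\le1$ the constant depends only on $L_5$. In particular $A_*=1+O(R^{-1})$.

Let $n^\sharp$ be the decaying solution of the transposed problem,
\[
\tfrac12(\partial_{k_1}n^\sharp+\partial_{k_2}n^\sharp\,i)+n^\sharp u_{0,t}j=\kappa\rho',\qquad \int n^\sharp\rho=\pi,
\]
where $\kappa\in\Hq$ is also unknown. Applying $\dagger$ turns this into a problem of the same type as that for $m^\sharp$, with potential $\overline{u_{0,t}}$. So $n^\sharp$ exists and satisfies \eqref{mbounds}, with $n^0$ in place of $m^0$. Pair the equation for $\partial_tm^\sharp$ with $n^\sharp$ and use $\ell(\partial_tm^\sharp)=0$. This gives $\partial_tM=-\frac1\pi\int n^\sharp(\partial_tu_{0,t})jm^\sharp$. After rescaling the part that contains $v$,
\begin{equation}\label{Mdot}
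R^2\partial_\tau M=-\frac1\pi\int n^\sharp(-i\xi)u^0_{0,t}\,jm^\sharp\,dk-\frac1\pi\int\mathsf a\,k^{-1}(-i\xi)V_{0,\tau}\,j\,k^{-1}\mathsf b\,dk,
\end{equation}
where $\mathsf a=n^\sharp(Rk)Rk$ and $\mathsf b=Rk\,m^\sharp(Rk)$.

The first integral vanishes when $n^\sharp,m^\sharp,u^0_{0,t}$ are replaced by $n^0,m^0,u^0$, since the integrand then has no radial part. By \eqref{mbounds}, this integral and its first $s-1$ derivatives in $\tau$ are bounded by $C\Gamma R^{-1}$.

Now differentiate the second integral $s-1$ times. Consider a term in which some derivative falls on $\mathsf a$ or $\mathsf b$. It contains $\xi^rV$ with $1\le r\le s-1$, and it gains a factor $R^{-1}$ from \eqref{mbounds}.
\begin{itemize}
\item If $\mathsf a$ and $\mathsf b$ each carry at most $s-2$ derivatives, we use their $E_1$ bounds and $\||k|^{-2}\xi^rV\|_{L^1}\le C\|g\|_{r+3/4}$.
\item If one of them carries $s-1$ derivatives, then $r=1$. We use its $E_0$ bound and $\||k|^{-1}\xi V\|_{L^1}\le C\|g\|_{9/4}$.
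\end{itemize}
The three numbers of derivatives add up to $s\ge5$, so at most one of them is at least $s-2$. Thus $\Gamma$ enters at most once, and these terms are bounded by $C\Gamma R^{-1}$.

The remaining term contains $(-i\xi)^sV$, which is the potential associated with $g^{(s)}$. If $\mathsf a=\mathsf b=1$, it equals $g^{(s)}j$ by \eqref{rightinv}. On the support of $V$, the functions $\mathsf a-1$, $\mathsf b-1$ and their first $\tau$-derivatives are bounded by $C_0R^{-1}$. Integrating in $\eta$, we see that each component of the difference from $g^{(s)}j$ is a sum of expressions
\[
\int e^{-i\tau\xi}\,\widehat{g^{(s)}}(\xi)\,c(\xi,\tau)\,d\xi,\qquad |c|+|\partial_\tau c|\le C_0R^{-1},
\]
and of their conjugates. Write $c(\xi,\tau)=c(\xi,0)+\int_0^\tau\partial_\tau c$. Plancherel's theorem and Minkowski's inequality bound the $L^2(J)$ norm of each expression by $C_0R^{-1}\|g^{(s)}\|_{L^2}$.

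This proves \eqref{Es} with $M$ in place of $D$. For derivatives of orders $1$ to $5$, the same computation involves only $\|g\|_5$ and gives the bound $C_0R^{-1}$. At $\tau=0$, \eqref{kappa} gives
\[
R^2M=-\frac{R^2}\pi\int n^0vjm^\sharp\,dk=g(0)j+O(R^{-1}).
\]
Hence \eqref{E5} also holds with $M$ in place of $D$. The constants $A_*,B_*$ are $1+O(R^{-1})$, so passing from $M$ to $D$ preserves both estimates.

\emph{Step 4: A fixed point.} Take $\chi_1\in C_c^\infty(-2,2)$ with $0\le\chi_1\le1$ and $\chi_1=1$ on $[-1,1]$. Put
\[
\Phi(g)=-\chi_1\cdot\big(R^2\,\overline{\lambda(\tau/R^2)}+\cE[g]_2\big).
\]
Since $\lambda(0)=0$, the functions $R^2\lambda(\tau/R^2)$, $R\ge1$, are bounded in $C^\infty(J)$. By \eqref{E5} we can fix $L_5$, and then a large $R$ with $C_0R^{-1}\le1/4$, so that $\Phi$ preserves the bound $\|g\|_5\le L_5$.

Let $s\geq6$, and assume in addition that $\|g^{(r)}\|_{L^2}\le L_r$ for $6\le r<s$. By \eqref{E5}, \eqref{Es} and interpolation of $\|g\|_{s-1/4}$,
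\[
\|\Phi(g)^{(s)}\|_{L^2}\le\tfrac12\|g^{(s)}\|_{L^2}+C_s',
\]
where $C_s'$ depends only on $s$ and $L_5,\dots,L_{s-1}$. Choose $L_s=2C_s'$ inductively. The functions supported in $J$ that satisfy all these bounds form a nonempty compact convex subset of $C^\infty$, and $\Phi$ maps it continuously into itself. The Schauder--Tychonoff theorem gives a fixed point. For $|\tau|\le1$ the equation $g=\Phi(g)$ is \eqref{goal}.
\end{proof}

\subsection{Two-scale blowup}
A mode of order $N\ge2$ makes the zero of the denominator degenerate. For $t<0$, the zero of its first component then splits into $N$ curves.

\begin{theorem}[Two-scale Blowup]\label{thm:two}
Let $\varepsilon>0$. Assume that $N\geq2$ and $p=2$, or that $N=2$ and $p\ge2$ is any integer. Then there is a Schwartz solution on some interval $[-\delta,0)$, of mass less than $N\pi+\varepsilon$, that satisfies \eqref{two} uniformly in $z$, with $T=0$. The constants $c_\nu$ are nonzero, and each $r_\nu$ is a smooth function of $|t|^{1/2}$ with $r_\nu(0)=2e^{-i\pi/4}h_\nu$.
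\end{theorem}

\begin{proof}
Let $\phi$ be a real function in $C_c^\infty(\{1<|k|<2\})$, and take $V=(\bar k/k)^N\db\phi$ in \eqref{pert}. The function that equals $m^0$ for $|k|\le R$ and $k^{-N}\exp(R^{-1}\phi(k/R)j)$ for $|k|\ge R$ is an exact mode of $u$. It has order $N$ and $A_*=1$. So Proposition \ref{prop:local} applies for large $R$, and it remains to control $D_2$ on the curves.

Put $(z,t)=(\zeta/R,\tau/R^2)$. The expansions below hold in $C^\infty_{\rm loc}$ in $(\zeta,\tau)$, uniformly for $\phi$ in a bounded subset of a finite-dimensional space. Let $(m^{\sharp,0},M^0)$ belong to the unperturbed potential $u^0$. By \eqref{taylor}, for $1\le|k|\le2$,
\[
m^{\sharp,0}(Rk)=R^{-N}\big(k^{-N}S+O(R^{-1})\big),\qquad S=\sum_{r<N}P_r(\zeta,\tau)k^r.
\]
Hence $K_{v_{z,t}}m^{\sharp,0}=O(R^{-N-1})$ in $E_0$. We have
\[
(m^\sharp-m^{\sharp,0},M-M^0)=\cP_{u_{z,t}}^{-1}\big(K_{v_{z,t}}m^{\sharp,0},0\big),\qquad \cP_{u_{z,t}}^{-1}=\cP_{u^0}^{-1}+O(R^{-1}).
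\]
So \eqref{kappa} gives $M=M^0+R^{-N-1}(Fj+O(R^{-1}))$, where now $\theta=k\zeta+ik^2\tau$ and
\[
F=-\frac1\pi\int k^{-1}e^{\bar\theta-\theta}V\,\overline{k^{-N}S}\,dk=\frac1\pi\int k^{-N-1}e^{-\theta}\phi\;\overline{\partial_k(e^\theta S)}\,dk .
\]
Since $M^0=-P_N+\cO_{N+1}$, it follows that
\[
R^ND\to-P_N,\qquad R^{N+1}M_2\to F^0+F\qquad(R\to\infty),
\]
where $F^0$ is a polynomial of weight $N+1$ that does not depend on $\phi$.

Rescale $\sigma$ so that $\tau=-\sigma^2$. The functions $\sigma^{-N}R^ND_1$, evaluated at $\zeta=\sigma Z$, are smooth and converge in $C^\infty_{\rm loc}$. Hence the curves of Proposition \ref{prop:local} converge smoothly to $\zeta=\sigma Z^0_\nu$. On these curves $M=B_*D_2j$, so $M_2$ is a nonzero constant multiple of $D_2$. Let $f_\nu(\sigma)$ be the restriction of $\sigma^{-N-1}R^{N+1}M_2$ to the $\nu$-th curve. It is smooth, and $\lambda_\nu$ is a nonzero constant multiple of $\sigma^2\overline{f_\nu}$.

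The recurrence $(r+1)P_{r+1}=-\zeta P_r-2i\tau P_{r-1}$ gives
\[
\partial_k(e^\theta S)=e^\theta\big(-NP_Nk^{N-1}+2i\tau P_{N-1}k^N\big).
\]
Since $P_N=0$ on the limiting curves, we conclude that
\begin{equation}\label{limit}
f_\nu(\sigma)\longrightarrow F^0(Z_\nu^0,-1)+\frac{2i\bar a_\nu}\pi\int k^{-1}(\bar k/k)^Ne^{\bar\theta-\theta}\phi\,dk
\end{equation}
in $C^\infty$ near $\sigma=0$. Here $\theta=2h_\nu\kappa+\kappa^2$ with $\kappa=e^{-i\pi/4}\sigma k$.

If $p=2$, choose $\phi$ so that $|\int k^{-1}(\bar k/k)^N\phi|$ is large. Then every $f_\nu(0)$ is nonzero for large $R$, and $\lambda_\nu=c_\nu|t|(1+o(1))$.

Now let $N=2$. The two curves are exchanged by $\sigma\mapsto-\sigma$, so it suffices to arrange that $f_2(\sigma)=\sigma^{p-2}+O(\sigma^{p-1})$. The coefficient of $\sigma^d$ in the integral in \eqref{limit} is $\int\gamma_d\phi$, where $\gamma_d$ is homogeneous of degree $d-1$. On circles, $\gamma_d$ is a trigonometric polynomial with frequencies in $[-d-5,d-5]$. The frequency $-d-5$ does occur, because $h_2>0$ and all Taylor coefficients of $e^{2h_2\bar\kappa+\bar\kappa^2}$ are positive. Hence $\operatorname{Re}(c\gamma_d)\not\equiv0$ for $c\ne0$. The degrees of homogeneity are distinct, so the real-linear map
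\[
\phi\mapsto\Big(\int\gamma_d\phi\Big)_{0\le d\le p-2}\in\C^{p-1}
\]
is onto. Restrict $\phi$ to a subspace on which it is bijective. The map from $\phi$ to the first $p-1$ Taylor coefficients of $f_2$ is continuous, and it converges locally uniformly to an affine bijection as $R\to\infty$. By Brouwer's theorem it takes the value $(0,\dots,0,1)$ for large $R$, at some $\phi$ in a fixed ball.

In both cases $\lambda_\nu=c_\nu|t|^{p/2}(1+o(1))$ with $c_\nu\neq0$. Proposition \ref{prop:formula}(2) and \eqref{lumps} complete the proof.
\end{proof}

\subsection{On the blowup rates}
Below mass $2\pi$, Theorem \ref{thm:class} gives $\|q(t)\|_{L^\infty}=(1+o(1))/|\lambda(t)|$ with $\lambda$ smooth. So the amplitude is either asymptotic to $c(T-t)^{-n}$ for an integer $n\ge1$, or it grows faster than every power. Theorem \ref{thm:law} realizes all these possibilities, including $\exp(1/(T-t))$ and oscillating rates. Every positive continuous function on $[-1,0)$ has a positive minorant that extends smoothly by zero to $t=0$. Therefore the amplitude can exceed any prescribed continuous function near the blowup time. By Theorem \ref{thm:two}, half-integer powers appear as soon as the mass is allowed to exceed $2\pi$.

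We do not classify the blowups of larger mass, and we make no claim about stability or about Gaussian data in particular.

\section{A quaternionic analysis}\label{sec:quat}
It remains to prove Lemma \ref{lem:modes} and Proposition \ref{prop:formula}.

\subsection{Modes}
The compact operator $h\mapsto uj\,\Ca h$ on $L^1\cap L^3$ has the same nonzero eigenvalues as $K_u$. Its transpose for the pairing $\operatorname{Re}\int nh$ is $n\mapsto(K_{\bar u}n^\dagger)^\dagger$. The Fredholm alternative proves part (1) of Lemma \ref{lem:modes}.

For the moment, assume only that $u$ is smooth and $O(|k|^{-2})$. Let $m\not\equiv0$ solve \eqref{dirac}. Where $m\ne0$, write $(\partial m)m^{-1}=a+bj$ with complex $a,b$. Taking real parts of $(dm)m^{-1}$ gives $a=\partial\log|m|^2$. For any solution $\psi$ of \eqref{dirac}, set $\omega=\partial\psi-(a+bj)\psi$. Using $\partial j=j\db$, we compute
\[
\db\omega=-bj\omega+\big\{(|b|^2-|u|^2-\db a)+(\partial u-au-\db b-\bar ab)j\big\}\psi .
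\]
The choice $\psi=m$ gives $\omega=0$, so the expression in braces vanishes. Therefore
\begin{equation}\label{derived}
\partial\db\log|m|^2=\db a=|b|^2-|u|^2,\qquad \db\omega=-bj\omega .
\end{equation}
It follows that
\[
W=\log|m|^2+\frac2\pi\int\log|k-k'|\,|u(k')|^2dk'
\]
is subharmonic on $\C$. If $m=O(|k|^{-N})$, then $W\le2(\pi^{-1}\|u\|_{L^2}^2-N)\log|k|+C$ for large $k$. By the maximum principle, $\|u\|_{L^2}^2\ge\pi N$. This proves part (2). If $m$ also vanishes at a point $k_0$, then $W-\log|k-k_0|^2$ is still subharmonic, and $\|u\|_{L^2}^2\ge\pi(N+1)$.

Under the assumptions of part (3), $m$ therefore has no zeros. Its expansion at infinity gives $a=-N/k+O(|k|^{-2})$ and $b=O(|k|^{-2})$. Integrating \eqref{derived}, we get
\[
\|b\|_{L^2}^2=\|u\|_{L^2}^2-\pi N<\pi .
\]
Let $m'$ be a mode of $u_{z,0}$. Then $\psi=e^{kz}m'$ solves \eqref{dirac}. The function $e^{-kz}\omega$ is $O(|k|^{-1})$ and solves \eqref{dirac} with the potential $-b_{z,0}$, whose mass is less than $\pi$. So $\omega=0$. Then $\psi$ and $m$ both satisfy $\partial w=(a+bj)w$ and $\db w=ujw$, and $m^{-1}\psi$ is constant. Both $|m|$ and $|m'|$ behave like powers of $|k|$ at infinity, so $z=0$ and $m'\in m\Hq$. This proves part (3).

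\subsection{Estimates for large parameters}
The functions $h=K_{u_{z,t}}w$ with $\|w\|_{E_0}\le1$ lie in a compact subset of $E_0$ that does not depend on $(z,t)$. Hence the functions $k'\mapsto u(k')jh(k')/(k-k')$, $k\in\C$, form a precompact subset of $L^1$. As $|z|+|t|\to\infty$, we have $e^{\bar\theta-\theta}\to0$ weak-$*$ in $L^\infty$, by the decay of Schwartz solutions of the linear equation. So $\|K_{u_{z,t}}^2\|\to0$. Since $(I-K)^{-1}=(I+K)(I-K^2)^{-1}$ and invertibility is an open condition, part (1) of Proposition \ref{prop:formula} follows.

Now let $t$ range over a compact interval on which $\Sigma(u)$ is not met, and put $U=u_{0,t}$. Let $e_z=e^{\bar k\bar z-kz}$ and $G_z=e_z^{-1}\Ca e_z=(\db+\bar z)^{-1}$. With $y=e_z^{-1}m_2$, the equation for $m$ reads
\[
y=G_z(U\bar m_1),\qquad (I+\mathcal T_z)m_1=1,\qquad \mathcal T_zh=\Ca\big(U\,\overline{G_z(U\bar h)}\big).
\]
The operator $G_z$ is convolution with a kernel of modulus $1/(\pi|k|)$, and $G_zh=\bar z^{-1}(h-G_z\db h)$. The operator $\Ca U$ gains one derivative in H\"older spaces. So $\mathcal T_z$ has norm $O(\jp z^{-1})$ on each $C^{r,1/2}$, $r\ge1$. The same holds for all its derivatives in $z$ and $t$, which only produce polynomials in $k,\bar k$ that are absorbed by the two factors $U$.

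We have $I+\mathcal T_z=(I-K)(I+K)$ with $K=K_{u_{z,t}}$, and $I+K=i^{-1}(I-K)i$. So $I+\mathcal T_z$ is injective, and it is invertible on these spaces by compactness of $\mathcal T_z$. Consequently, uniformly in $k$,
\begin{equation}\label{largez}
m_1-1=O(\jp z^{-1}),\qquad y=\bar z^{-1}U+O(|z|^{-2})\quad(z\to\infty).
\end{equation}
The first estimate holds for all derivatives in $k,z,t$, and the second for all derivatives in $k$. Since $q=-\frac1\pi\int e_z^{-1}\bar Um_1\,dk$, integration by parts shows that $q$ is a smooth function of $t$ with values in $\Sch$.

\subsection{The equation for $q$}
Here $\partial,\db$ act in $z$. The function $\psi=e^\theta m$ solves \eqref{dirac} in $k$, with the fixed potential $u$. If $(\psi_1,\psi_2)$ is a solution, then so are
\[
(\partial\psi_1,\db\psi_2),\quad(\db\psi_1,\partial\psi_2),\quad(\partial_t\psi_1,\partial_t\psi_2),\quad(c\psi_1,\bar c\psi_2),\quad(c\psi_2,-\bar c\psi_1),
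\]
for any $c=c(z,t)$. A solution that is $e^\theta O(|k|^{-1})$ vanishes, because $u_{z,t}$ has no mode.

Write $m_1\sim1+\sum\alpha_rk^{-r}$ and $m_2\sim\sum\beta_rk^{-r}$, so that $\beta_1=-\bar q$. The uniqueness just stated gives
\begin{equation}\label{lax}
\db\psi_1=q\psi_2,\qquad \partial\psi_2=-\bar q\psi_1 .
\end{equation}
Comparing coefficients, we find
\[
\db\alpha_1=-|q|^2,\qquad \beta_2=-\bar q\alpha_1+\partial\bar q,\qquad \beta_3=-\bar q\alpha_2-\partial\beta_2 .
\]
With these relations, the same argument gives
\begin{align*}
\partial_t\psi_1&=i\partial^2\psi_1-iq\,\db\psi_2+i(\db q)\psi_2-2i(\partial\alpha_1)\psi_1,\\
\partial_t\psi_2&=-i\db^2\psi_2-i\bar q\,\partial\psi_1+i(\partial\bar q)\psi_1+2i\,\overline{\partial\alpha_1}\,\psi_2 .
\end{align*}
The coefficient of $e^\theta k^{-1}$ in the last equation yields
\[
q_t=i(\partial^2+\db^2)q-4iq\operatorname{Re}\partial\alpha_1 .
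\]
By \eqref{largez},
\[
\alpha_1=-\frac1\pi\int U\bar y\,dk=-\frac{\|u\|_{L^2}^2}{\pi z}+O(|z|^{-2}).
\]
Hence $\alpha_1=-\db^{-1}|q|^2$ and $\|q\|_{L^2}=\|u\|_{L^2}$. This proves part (2) of Proposition \ref{prop:formula}.

\subsection{Inversion}
Take $t=0$. By \eqref{lax}, the function $\psi^\dagger=e^{kz}(m_1-\bar yj)$ solves \eqref{dirac} in the variable $z$, with the potential $q$. Suppose that $e^{\bar k\bar z-kz}q$ has a mode for some $k$. By Lemma \ref{lem:modes}, it has a co-mode $n=cz^{-r-1}+O(|z|^{-r-2})$ with $c\ne0$ and $r\ge0$. The function $w=e^{-kz}\partial_{k_1}^r\psi^\dagger$ solves \eqref{dirac} with this potential, and $w=z^r(1+O(|z|^{-1}))$ by \eqref{largez}. Then \eqref{green} gives $\pi c=0$, a contradiction.

So $\Sigma(q(0))$ does not meet $\C\times\{0\}$, and $m_1-\bar yj$ is the normalized solution in \eqref{formula} for the potential $q(0)$. By \eqref{largez}, the coefficient of $z^{-1}$ in its second component is $-\bar u$. Thus applying \eqref{formula} at $t=0$ to $q(0)$ returns $u$, and the map $u\mapsto q(0)$ is an involution on the set of potentials $u$ for which $\Sigma(u)$ does not meet $\C\times\{0\}$. This proves part (3) of Proposition \ref{prop:formula}.

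\begin{thebibliography}{99}
\bibitem{APP} V.~A. Arkadiev, A.~K. Pogrebkov, M.~C. Polivanov, Inverse scattering transform method and soliton solutions for Davey--Stewartson II equation, \emph{Physica D} 36 (1989).
\bibitem{Bar} C. B\"ar, Lower eigenvalue estimates for Dirac operators, \emph{Math. Ann.} 293 (1992).
\bibitem{CL} X. Chen, E. Lenzmann, Finite-time blow-up for the Calogero--Sutherland derivative NLS on $\mathbb T$, arXiv:2605.28789.
\bibitem{DS} A. Davey, K. Stewartson, On three-dimensional packets of surface waves, \emph{Proc. Roy. Soc. London A} 338 (1974).
\bibitem{FLPP} D. Ferus, K. Leschke, F. Pedit, U. Pinkall, Quaternionic holomorphic geometry: Pl\"ucker formula, Dirac eigenvalue estimates and energy estimates of harmonic 2-tori, \emph{Invent. Math.} 146 (2001).
\bibitem{FA} A.~S. Fokas, M.~J. Ablowitz, On the inverse scattering transform of multidimensional nonlinear equations related to first-order systems in the plane, \emph{J. Math. Phys.} 25 (1984).
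\bibitem{GS} J.-M. Ghidaglia, J.-C. Saut, On the initial value problem for the Davey--Stewartson systems, \emph{Nonlinearity} 3 (1990).
\bibitem{HQW} D. Huang, X. Qin, X. Wang, Multi-scale self-similar finite-time blowups of the Constantin--Lax--Majda model for the 3D Euler equations, arXiv:2401.14615.
\bibitem{Hu} Y.~C. Huang, On the Moutard transformation singularity for the Davey--Stewartson II equation, arXiv:2502.11590.
\bibitem{JLR} J. Jendrej, A. Lawrie, C. Rodriguez, Dynamics of bubbling wave maps with prescribed radiation, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).
\bibitem{JK} U. Jeong, T. Kim, Quantized blow-up dynamics for Calogero--Moser derivative nonlinear Schr\"odinger equation, arXiv:2412.12518.
\bibitem{JKKK} U. Jeong, K. Kim, T. Kim, S. Kwon, Classification of single-bubble blow-up solutions for Calogero--Moser derivative nonlinear Schr\"odinger equation, arXiv:2601.07410.
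\bibitem{KS} C. Klein, J.-C. Saut, A numerical approach to blow-up issues for Davey--Stewartson II type systems, arXiv:1406.1146.
\bibitem{KSt} C. Klein, N. Stoilov, Numerical study of blow-up mechanisms for Davey--Stewartson II systems, arXiv:1712.08814.
\bibitem{LV} E. Lakshtanov, B. Vainberg, Solution of the initial value problem for the focusing Davey--Stewartson II system, arXiv:1604.01182; see also arXiv:1803.00955.
\bibitem{MR} Y. Martel, P. Rapha\"el, Strongly interacting blow up bubbles for the mass critical nonlinear Schr\"odinger equation, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).
\bibitem{NRT} A. Nachman, I. Regev, D. Tataru, A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on, \emph{Invent. Math.} 220 (2020).
\bibitem{Oz} T. Ozawa, Exact blow-up solutions to the Cauchy problem for the Davey--Stewartson systems, \emph{Proc. Roy. Soc. London A} 436 (1992).
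\bibitem{P1} P. Perry, Global well-posedness and long-time asymptotics for the defocussing Davey--Stewartson II equation in $H^{1,1}(\C)$, \emph{J. Spectr. Theory} 6 (2016).
\bibitem{P2} P. Perry, Soliton solutions and their (in)stability for the focusing Davey--Stewartson II equation, \emph{Nonlinearity} 31 (2018).
\bibitem{Sung} L.-Y. Sung, An inverse scattering transform for the Davey--Stewartson II equations I--III, \emph{J. Math. Anal. Appl.} 183 (1994).
\bibitem{Ta} I.~A. Taimanov, The Moutard transformation for the Davey--Stewartson II equation and its geometrical meaning, arXiv:2111.07251.
\end{thebibliography}

\end{document}
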